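\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\C}{\mathcal C}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Branched projective structures with arbitrary holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a closed oriented surface of genus $g\geq 2$, and let $\M_{k,\rho}$ be the space of branched projective structures on $S$ with holonomy $\rho$ and total branching order $k$. For $k$ of the admissible parity, we show that $\M_{k,\rho}$ is connected for every non-elementary $\rho$ when $k\geq 3g-3$, and for every $\rho$ when $k>4g$. For each $k\leq 2g-3$, connectedness fails for some non-elementary $\rho$. We deduce that two branched projective structures, of any branching orders, have the same holonomy if and only if they become equal after finitely many bubblings. This answers a question of Gallo, Kapovich and Marden.
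\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq2$. A branched projective structure on $S$ is described by a developing map from the universal cover of $S$ to $\CP$. This map is locally a finite branched covering, and it is equivariant under a representation $\rho:\pi_1(S)\to\mathrm{PSL}(2,\mathbb C)$, the holonomy. The work of Gallo, Kapovich and Marden \cite{GKM} and of Le Fils \cite{LF1,LF2} tells us which holonomies occur with a given amount of branching. Our subject is the relation between the different structures that share a holonomy.

Three surgeries produce such structures. Grafting inserts an annulus along a closed curve. Bubbling inserts a slit sphere along an arc, and raises the total branching order by two. Moving branch points deforms a structure continuously inside the space $\M_{k,\rho}$ of marked structures with holonomy $\rho$ and total branching order $k$.

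When $\rho$ is quasi-Fuchsian, Goldman \cite{Go} showed that grafting accounts for all unbranched structures, and Calsamiglia, Deroin and Francaviglia \cite{CDF} proved that $\M_{k,\rho}$ is connected for every even $k>0$. Both proofs cut $S$ along the preimage of the limit circle, which has no counterpart for a general representation. To our knowledge, connectedness was not known for any other non-elementary holonomy. We show that the hypothesis on $\rho$ can be dropped once $k$ exceeds a linear bound in the genus.

\begin{theorem}[Main result]\label{t:main}
Let $\rho:\pi_1(S)\to\mathrm{PSL}(2,\mathbb C)$ be a representation. Let $k$ be even if $\rho$ lifts to $\mathrm{SL}(2,\mathbb C)$, and odd otherwise. Assume that either
\begin{enumerate}
\item $\rho$ is non-elementary and $k\geq 3g-3$, or
\item $k>4g$.
\end{enumerate}
Then $\M_{k,\rho}$ is non-empty and connected. Each of its elements can be reached from any given structure with holonomy $\rho$ and order at most $k$ by bubbling and moving branch points.
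\end{theorem}

For $k$ of the other parity, $\M_{k,\rho}$ is empty \cite{GKM}. The representation need not be discrete or faithful, and its image may contain elliptic and parabolic elements.

Problem 12.1.2 of \cite{GKM} asks whether grafting, bubbling and their inverses suffice to pass between any two structures with the same holonomy. Baba \cite{Ba} answered this for unbranched structures with generic holonomy. For quasi-Fuchsian holonomy, \cite{CDF} gives a positive answer if moving branch points is also allowed. Ruffoni dispensed with this extra surgery for generic quasi-Fuchsian structures with two branch points \cite{Ru1}. He also showed that an unbranched quasi-Fuchsian structure and the uniformizing one have a common bubbling \cite{Ru2}. Theorem~\ref{t:main} leads to a complete answer, in which grafting is not needed and all the bubblings can be done first.

\begin{theorem}\label{t:common}
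Two branched projective structures on $S$ have the same holonomy if and only if there is a third structure that is obtained from each of them by finitely many bubblings.
\end{theorem}

There is no restriction here on the holonomy or on the branch points. A bubbling arc is allowed to end at a branch point. Without this convention no bubbling could alter a multiple branch point; see also Remark~\ref{r:simple}.

Unlike in the quasi-Fuchsian case, a lower bound on $k$ that grows with $g$ is necessary in Theorem~\ref{t:main}.

\begin{prop}\label{p:examples}\leavevmode
\begin{enumerate}
\item For each $0\leq k\leq 2g-3$ there is a non-elementary $\rho$ such that $\M_{k,\rho}$ is disconnected.
\item For each even $k$ with $2\leq k\leq 2g-6$ there is a non-elementary $\rho$ such that $\M_{k,\rho}$ has infinitely many components consisting of structures with surjective developing map.
\end{enumerate}
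\end{prop}

The first item is a variant of an example in \cite{CDF}; see also \cite{Ta}. The second shows that the image of the developing map is not the only invariant of components.

\subsection{Additional remarks and open problems}

Consider the smallest integer that could replace $3g-3$ in Theorem~\ref{t:main}(1). By Proposition~\ref{p:examples} it is at least $2g-2$. We expect that it equals $2g-2$, but we do not prove this. The range $2g-2\leq k\leq 3g-4$ remains open; in genus two it consists of $k=2$ alone. Nor does our argument recover the quasi-Fuchsian theorem of \cite{CDF} for $k<3g-3$.

The inequality $k\geq3g-3$ is used only once, to show that every component approaches one particular conformal structure. By Proposition~\ref{p:unique}, this property implies connectedness for every $k$ when $\rho$ is non-elementary.

\subsection{Structure of the paper}

As in \cite{Ma} and \cite{GKM}, we regard a structure as a line subbundle of a projectively flat bundle of rank two. Allowing line subsheaves enlarges the space of structures to one that is proper over Teichm\"uller space. This space is introduced in Section~\ref{s:prelim}, where we also prove Proposition~\ref{p:examples}. Section~\ref{s:bubbling} converts movements of branch points into bubblings. In Section~\ref{s:conformal} we show that the closure of each component maps onto Teichm\"uller space. In Section~\ref{s:degeneration} we show that, over a well chosen Riemann surface, all these closures meet a single connected set of smooth points. The theorems follow in Section~\ref{s:proof}. The Appendix contains the deformation theory.

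Deducing connectedness from a smooth enlargement and a degenerate locus is a classical strategy; compare \cite{DM}. The infinitesimal computation in the Appendix is of the kind used by Biswas, Heu and Hurtubise \cite{BHH}, following Heu \cite{He}, to study stability along isomonodromic deformations. The derivative of the projection to Teichm\"uller space was studied by Francaviglia and Ruffoni \cite{FR}. For related moduli spaces, see \cite{Bi,DFT}.

\section{Definitions and preliminaries}\label{s:prelim}

\subsection{Branched projective structures}

Let $T_g$ be the Teichm\"uller space of $S$, a contractible Stein manifold of dimension $3g-3$. Let $\mathcal X\to T_g$ be the universal curve, with fibres $X_t$. We fix a representation $\rho$. It is \textbf{non-elementary} if it has no finite orbit in $\mathbb H^3\cup\CP$.

\begin{definition}
We denote by $\D_k$ the set of pairs $(t,D)$, where $t\in T_g$ and $D:\widetilde X_t\to\CP$ is a non-constant $\rho$-equivariant holomorphic map whose branch divisor on $X_t$ has degree $k$.
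\end{definition}

Such a pair is a marked branched projective structure (BPS) together with a developing map, and $\M_{k,\rho}$ is the quotient of $\D_k$ by the centralizer of $\rho$. We use the following existence results. The first is due to Gallo, Kapovich and Marden \cite{GKM}, with a case in genus two completed in \cite{LF1}. The second is contained in \cite[Corollary 1.2]{LF2}.

\begin{theorem}\label{t:existence}\leavevmode
\begin{enumerate}
\item A non-elementary representation is the holonomy of a BPS of order at most $1$.
\item Every representation is the holonomy of a BPS of order at most $2g+2$.
\end{enumerate}
\end{theorem}

A \textbf{bubbling arc} is an embedded arc $\gamma\subset S$ that has no branch point in its interior and whose lifts are mapped injectively by $D$. All our arcs will be piecewise circular in projective charts. To \textbf{bubble} along $\gamma$, slit $S$ along $\gamma$, slit $\CP$ along the developed arc, and glue the two crosswise. The marking and the holonomy are unchanged, and the order of each endpoint goes up by one. Deforming $\gamma$ through bubbling arcs with fixed endpoints does not change the result \cite[Lemma 2.8]{CDF}. We write $\sigma\leq\tau$ if $\tau$ is obtained from $\sigma$ by finitely many bubblings.

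\subsection{Line subsheaves}

Let $P\to\mathcal X$ be the flat $\CP$-bundle with monodromy $\rho$. We have $H^2(\mathcal X,\mathcal O)=0$, since $\mathcal X$ is a family of compact curves over a Stein base. We also have $H^3(\mathcal X,\mathbb Z)=0$, since $\mathcal X$ has the homotopy type of $S$. So $H^2(\mathcal X,\mathcal O^*)=0$, and $P$ is the bundle of lines in a holomorphic vector bundle $E$ of rank two. Write $E_t$ for its restriction to $X_t$, and $e=\deg E_t$.

We call a local trivialization of $E$, or of a twist of $E$ by a line bundle, \textbf{flat} if it induces a flat trivialization of $P$. Two flat trivializations differ locally by a scalar function times a constant matrix of $\mathrm{SL}(2,\mathbb C)$.

An equivariant holomorphic map $D$ on $\widetilde X_t$ is the same thing as a line subbundle $L\subset E_t$. Its derivative is a morphism $T_{X_t}\to\mathcal Hom(L,E_t/L)$. If $D$ is not constant and has branch divisor $B$, it follows that
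\begin{equation}\label{e:degree}
L^{-2}\otimes\det E_t\cong T_{X_t}(B),\qquad \deg B=e-2\deg L+2g-2 .
\end{equation}

\begin{definition}
For $k\equiv e\pmod 2$, let $\Q_k$ be the set of triples $(t,M,[\phi])$, where $t\in T_g$, $M$ is an isomorphism class of line bundles of degree $(e+2g-2-k)/2$ on $X_t$, and $\phi:M\to E_t$ is a non-zero morphism, taken up to scalars. Let $p:\Q_k\to T_g$ be the projection.
\end{definition}

Write $\phi=(u,v)$ in a flat trivialization of $M^{-1}\otimes E_t$. The forms $u\,dv-v\,du$ glue to the \textbf{Wronskian}
\[
W(\phi)\in H^0(X_t,K\otimes M^{-2}\otimes\det E_t),
\]
where $K$ is the canonical bundle. It is quadratic in $\phi$. The image of $\phi$ lies in a unique line subbundle, and so defines an equivariant map. This map is constant exactly when $W(\phi)=0$, and its value is then a fixed point of $\rho$. By \eqref{e:degree}, $\D_k$ is the subset of $\Q_k$ where $\phi$ vanishes nowhere and $W(\phi)\neq0$. On this subset the branch divisor is the divisor of $W(\phi)$.

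The next statement is proved in the Appendix. We identify the cotangent space of $T_g$ at $t$ with $H^0(X_t,K^2)$.

\begin{prop}\label{p:Q}
The set $\Q_k$ is a complex analytic space, and $p$ is holomorphic and proper. Moreover:
\begin{enumerate}
\item $\Q_k$ is smooth of dimension $k$ at every point where $W(\phi)$ is not identically zero;
\item $\Q_k\setminus\D_k$ is a closed analytic subset, and the developing maps vary holomorphically over $\D_k$;
\item at a point of $\D_k$ with branch divisor $B$, the annihilator of the image of $dp$ is $H^0(X_t,K^2(-B))$.
\end{enumerate}
\end{prop}

Thus $\D_k$ is a complex manifold. By (1) and (2), the closure $\overline\C$ of a connected component $\C$ of $\D_k$ is an irreducible component of $\Q_k$ of dimension $k$, and distinct components have distinct closures.

We give $\M_{k,\rho}$ the quotient topology. For non-elementary $\rho$ this is the topology of \cite{CDF}. Indeed, the centralizer is then trivial, and $\M_{k,\rho}$ is a complex $k$-manifold to which every holomorphic family of structures maps holomorphically \cite[Appendix]{CDF}. So $\D_k\to\M_{k,\rho}$ is a holomorphic bijection of $k$-manifolds, hence a biholomorphism.

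\subsection{Examples}

The material in this subsection is not used later.

\begin{proof}[Proof of Proposition~\ref{p:examples}]
(1) Take a Riemann surface of genus $g$ with an antiholomorphic involution that fixes two disjoint circles pointwise, and choose a point $x$ on the first circle. Since $k<2g-2$, there is a unique conformal hyperbolic metric with cone angle $2\pi(k+1)$ at $x$ and no other singularity \cite{Tr}. It defines a BPS of order $k$ that develops into the upper half-plane $\mathbb H$. Its holonomy $\rho$ is real, with Euler number $\pm(2g-2-k)\neq0$, and so is non-elementary.

The condition that $D$ takes values in $\mathbb H$ is open in $\D_k$, because it can be checked on a compact fundamental domain. It is closed because non-constant holomorphic maps are open. By uniqueness of the metric the involution is an isometry, so the second circle is a smooth simple closed geodesic. Grafting along it gives a point of $\D_k$ that violates the condition.

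(2) Put $d=g-1-k/2\geq2$, and let $S'$ have genus two. Define a covering $f$ of $S'$ of degree $d$, branched over $k$ points, as follows. The monodromy is $(1\,2)$ around each of these points, $(1\,2\cdots d)$ along one standard generator, and trivial along the others. The source has genus $g$, and we identify it with $S$. The monodromy group is primitive and $f$ is branched, so $f$ factors through no non-trivial unbranched covering of $S'$. Hence $f_*:\pi_1(S)\to\pi_1(S')$ is onto. Let $\rho'$ be a Fuchsian representation of $\pi_1(S')$, and put $\rho=\rho'\circ f_*$.

Grafting gives infinitely many unbranched structures $\sigma'=(X',D')$ on $S'$ with holonomy $\rho'$ and with $D'$ onto \cite{Go}. For each of them, let $H(\sigma')$ be the set of $(t,D)\in\D_k$ such that $D=D'\circ F$ for some $f_*$-equivariant holomorphic map $F:\widetilde X_t\to\widetilde X'$. This set contains $f^*\sigma'$, and its developing maps are onto.

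The set $H(\sigma')$ is open. Indeed, $D'$ is a local biholomorphism and $S$ is compact, so a small equivariant perturbation of $D'\circ F$ lifts to one of $F$. It is also closed. Along a convergent sequence in $\D_k$, the maps $F$ are $1$-Lipschitz for the Poincar\'e metrics. The image of a base point is therefore moved a bounded distance by a fixed generating set of $\pi_1(S')$, so it stays in a compact set. Thus the maps $F$ subconverge.

Finally, a point $(t,D)$ lies in only finitely many sets $H(\sigma')$. By the theorem of de Franchis and Severi, $X_t$ has finitely many non-constant maps to curves of genus two, up to isomorphism. Such a map determines the marking of $X'$, because $f_*$ is onto, and together with $D$ it determines $D'$. As each $H(\sigma')$ is a non-empty union of components, these sets together contain infinitely many components.
\end{proof}

\section{Moving branch points and bubbling}\label{s:bubbling}

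In this section we show that the connectedness of $\D_k$ yields common bubblings.

We describe a branched covering of the closed unit disc $\overline{\mathbb D}$ by its monodromy along a \textbf{system of loops}. Such a system is given by disjoint simple paths from a boundary point to some marked points, which include the critical values. The loops are ordered so that their product is the boundary. Two consecutive loops determine an arc between their marked points, obtained by joining their paths. The Hurwitz move $(\ell,\ell')\mapsto(\ell',\ell'^{-1}\ell\ell')$ on two consecutive loops gives a new system, in which the two marked points have exchanged their order. Permutations are multiplied from left to right.

Let $x$ be a branch point of local degree $r\geq2$. Take a closed disc $U$ around $x$ and a chart $U\to\overline{\mathbb D}$ which is a covering of degree $r$ branched only at $x$. Let $a$ be its critical value and let $b\in\mathbb D\setminus\{a\}$. In a system of loops around $(b,a)$, number the sheets so that the monodromy is $(1,\zeta)$, where $\zeta=(1\,2\cdots r)$. Put $\mu=(1\,2)\zeta$. Thus $\mu=(1\,3\cdots r)$ if $r\geq3$, and $\mu=1$ if $r=2$.

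\begin{definition}
An \textbf{elementary move} replaces this covering by the one with monodromy $((1\,2),\mu)$, glued along the same boundary, or makes the inverse replacement.
\end{definition}

The new covering is again a disc. It is obtained by cutting and regluing along two lifts of an arc from $a$ to $b$, so this is a movement of branch points in the sense of \cite{CDF}. For $r=2$ it moves the critical value from $a$ to $b$. For $r\geq3$ it splits a simple branch point off $x$.

\begin{lemma}\label{l:chain}
If $\D_k$ is connected, then any two of its points are related by finitely many elementary moves.
\end{lemma}

\begin{proof}
Moves with $r\geq 3$ take any point into the set $\D_k^{s}$ of structures with only simple branch points. The complement of $\D_k^s$ is therefore a proper analytic subset of $\D_k$, and $\D_k^s$ is connected. It remains to relate a point $(t,D)\in\D_k^s$ to all nearby points $(t',D')$.

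Choose disjoint discs $U_1,\dots,U_k$ as above around the branch points of $D$, and trivialize $\mathcal X$ smoothly near $t$. Then $D'$ is $C^1$-close to $D$ on a fundamental domain. Outside slightly smaller discs $D$ is a local diffeomorphism, so there $D'=D\circ\Phi$, where $\Phi$ is an equivariant embedding close to the identity. By the argument principle, $D'$ restricts to a double covering of $\overline{\mathbb D}$ on the disc bounded by $\Phi^{-1}(\partial U_i)$. Such a covering is determined, relative to its boundary, by its critical value. So at most $k$ moves with $r=2$ take $(t,D)$ to $(t',D')$.
\end{proof}

An elementary move is a bubbling followed by a debubbling, and the first arc can be taken as short as we like.

\begin{lemma}\label{l:exchange}
Let $\sigma'$ be obtained from $\sigma$ by an elementary move on the chart $U\to\overline{\mathbb D}$. There is a point $v\in\mathbb D$ with the following property. Every sufficiently short segment $[v,c]$ has a lift $\gamma\subset U$ such that the bubbling of $\sigma$ along $\gamma$ is also a bubbling of $\sigma'$.
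\end{lemma}

\begin{proof}
We first express a bubbling in terms of monodromy. Suppose that two consecutive loops have monodromy $(\nu,1)$, and bubble along the lift of their arc that ends on sheet $1$. Over $\overline{\mathbb D}$ the new sphere is an extra sheet, which we number $0$. The rest of the sphere is a cap on the boundary circle of that sheet. Put $s=(0\,1)$. The second loop now has monodromy $s$, while the product of the two loops and all other loops keep their monodromy. So bubbling is the substitution
\begin{equation}\label{e:bubble}
(\nu,1)\longmapsto(\nu s,s).
\end{equation}

Three Hurwitz moves act as follows:
\[
(\zeta,s)\mapsto\big(s,(0\,2\cdots r)\big)\mapsto\big((0\,2\cdots r),(1\,2)\big)\mapsto\big((1\,2),(0\,1\,3\cdots r)\big)=\big((1\,2),\mu s\big).
\]
Here $(0\,1\,3\cdots r)$ means $(0\,1)$ when $r=2$. Consequently
\begin{equation}\label{e:two}
(\zeta,s,s)\ \text{ around }(a,b,c)
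\qquad\text{and}\qquad
\big((1\,2),\mu s,s\big)\ \text{ around }(b,a,c)
\end{equation}
describe the same covering, provided the second system comes from the first by three Hurwitz moves on the first two loops. By \eqref{e:bubble}, this covering with its cap is a bubbling of $(\zeta,1,1)$ along an arc over $b$ and $c$. It is also a bubbling of $((1\,2),\mu,1)$ along an arc over $a$ and $c$.

Let $\Sigma$ be the system around $(b,a)$ that defines the elementary move. Let $\Sigma_0$ be the system around $(a,b)$ that three Hurwitz moves take to $\Sigma$. The covering $(1,\zeta)$ in $\Sigma$ reads $(\zeta,1)$ in $\Sigma_0$.

If this is the covering of $\sigma$, take $v=b$. Split the loop of $\Sigma_0$ around $b$ into two loops whose arc is the short segment $[b,c]$, and use the result as the first system in \eqref{e:two}. For the inverse move, take $v=a$, split the loop of $\Sigma$ around $a$ in the same way, and use the result as the second system. In both cases, forgetting $c$ turns the two systems into $\Sigma_0$ and $\Sigma$. So the two debubblings of \eqref{e:two} are $\sigma$ and $\sigma'$. All the surgeries replace a disc by a disc and leave $S\setminus U$ unchanged, so the markings agree.
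\end{proof}

\begin{lemma}\label{l:commute}
Suppose that $\sigma\leq\tau$ and that $\sigma'$ is obtained from $\sigma$ by an elementary move. Then there is a bubbling $\tau'$ of $\tau$ with $\sigma'\leq\tau'$.
\end{lemma}

\begin{proof}
Write $\sigma=\tau_0,\tau_1,\dots,\tau_n=\tau$, where $\tau_j$ is the bubbling of $\tau_{j-1}$ along an arc $\gamma_j$. The points of $\sigma$ through which these successive cuts pass form a finite union $G$ of circular arcs and points. The complement of $G$ embeds projectively in every $\tau_j$.

Apply Lemma~\ref{l:exchange} to a short segment in a generic direction. Its lift $\gamma$ meets $G$ at most at its origin. So $\gamma$ persists as a bubbling arc in each $\tau_{j}$, and it meets the next arc $\gamma_{j+1}$ at most at its origin. Let $\tau_j'$ be the bubbling of $\tau_j$ along $\gamma$.

We claim that $\tau'_j$ is a bubbling of $\tau'_{j-1}$. If the origin of $\gamma$ is an interior point of $\gamma_j$, push $\gamma_j$ slightly off it, to the side away from $\gamma$. This changes neither $\tau_j$ nor the position of $\gamma$ in $\tau_j$. We may thus assume that the two arcs share at most an endpoint. Bubbling along both, in either order, then amounts to cutting $\tau_{j-1}$ along both and inserting two slit spheres. This proves the claim.

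Hence $\sigma'\leq\tau'_0\leq\tau'_n$, and we take $\tau'=\tau'_n$.
\end{proof}

\begin{prop}\label{p:common}
If $\D_k$ is connected and $\sigma,\sigma'\in\D_k$, then there is a structure $\tau$ with $\sigma\leq\tau$ and $\sigma'\leq\tau$.
\end{prop}

\begin{proof}
Start from $\sigma\leq\sigma$, and apply Lemma~\ref{l:commute} along a chain of moves given by Lemma~\ref{l:chain}.
\end{proof}

\section{Moving the conformal structure}\label{s:conformal}

A component of dimension at least $3g-3$ could a priori lie over a proper subvariety of $T_g$. We use the Wronskian to exclude this.

\begin{lemma}\label{l:rank}
Suppose that $\rho$ fixes no point of $\CP$. On every component $\C$ of $\D_k$, the maximal rank of $dp$ is $\min(k,3g-3)$.
\end{lemma}

\begin{proof}
Suppose that the maximal rank $r$ is smaller than both $k$ and $3g-3$. By the constant rank theorem, $p$ restricts on some open set $\Omega\subset\C$ to a submersion onto a locally closed submanifold $V\subset T_g$ of dimension $r$. Fix $t\in V$ and a non-zero $q\in H^0(X_t,K^2)$ that annihilates $T_tV$. The fibre $F=\Omega\cap p^{-1}(t)$ has dimension $k-r>0$.

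By Proposition~\ref{p:Q}(3), the branch divisor of every point of $F$ satisfies $B\leq\operatorname{div}q$. So only finitely many divisors $B$ occur on $F$. By \eqref{e:degree}, only finitely many line bundles $L$ occur as well. Since $F$ is infinite, two of its points are given by linearly independent morphisms $\phi_0,\phi_1$ from the same $L$ to $E_t$.

For all small $\lambda$, the morphism $\phi_0+\lambda\phi_1$ defines a point of $F$. Infinitely many of these points have the same branch divisor, so their Wronskians lie on one line $\mathbb C\,W_0$. As $W$ is quadratic, it follows that
\[
W(\lambda_0\phi_0+\lambda_1\phi_1)=R(\lambda_0,\lambda_1)\,W_0
\]
for a binary quadratic form $R$. A non-trivial zero of $R$ gives a non-zero morphism with zero Wronskian. This yields a fixed point of $\rho$, a contradiction.
\end{proof}

\begin{prop}\label{p:onto}
Suppose that $k>4g-4$, or that $k\geq3g-3$ and $\rho$ fixes no point of $\CP$. Then $p(\overline\C)=T_g$ for every component $\C$ of $\D_k$.
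\end{prop}

\begin{proof}
The map $p$ is a submersion at some point of $\C$. In the first case this follows from Proposition~\ref{p:Q}(3), since $K^2(-B)$ has negative degree. In the second it is Lemma~\ref{l:rank}. By Remmert's proper mapping theorem, $p(\overline\C)$ is a closed analytic subset of $T_g$. It has interior points, so it is all of $T_g$.
\end{proof}

\section{Degenerating to a given structure}\label{s:degeneration}

Fix a point of $\D_{k_0}$, given by $t_0\in T_g$ and a line subbundle $L_0\subset E_{t_0}$. Write $X=X_{t_0}$, and let $k=k_0+2m$ with $m\geq0$. Consider
\[
Z=\{(t_0,M,[\phi])\in\Q_k:\ \phi(M)\subset L_0\}.
\]
Its points are the inclusions $L_0(-\Delta)\to E_{t_0}$, where $\Delta$ is an effective divisor of degree $m$. One may picture them as the given structure with $m$ bubbles attached along arcs that have shrunk to points.

The set $Z$ is the image of the symmetric product $\operatorname{Sym}^mX$, so it is connected. By Proposition~\ref{p:Q}(1), it consists of smooth points of $\Q_k$. Put
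\[
\delta=m+k_0-2g+2 .
\]

\begin{lemma}\label{l:avoid}
Let $Y$ be a non-empty compact analytic subset of $p^{-1}(t_0)$ that is disjoint from $Z$. Then $0\leq\dim Y\leq\delta$. If $\delta=0$, then $k_0=2g-2$.
\end{lemma}

\begin{proof}
At a point of $Y$, the composition $M\to E_{t_0}\to E_{t_0}/L_0$ is not zero. Since $\deg M=\deg L_0-m$, its divisor has degree $e-2\deg L_0+m$, which equals $\delta$ by \eqref{e:degree}. Thus $\delta\geq0$, and taking this divisor defines a holomorphic map $Y\to\operatorname{Sym}^\delta X$.

Over a divisor $\Delta$ we have $M\cong(E_{t_0}/L_0)(-\Delta)$. We can scale $\phi$ in exactly one way so that it lifts the inclusion of $M$ in $E_{t_0}/L_0$. These lifts form an affine space over $\Hom(M,L_0)$. Each fibre of $Y\to\operatorname{Sym}^\delta X$ is therefore a compact analytic subset of an affine space, and so is finite. Hence $\dim Y\leq\delta$.

If $\delta=0$, a point of $Y$ gives a splitting $E_{t_0}=L_0\oplus M$. The line bundle $L_0^{-1}\otimes M$ is then a direct summand of $\mathcal End(E_{t_0})$. The latter bundle is flat, since its transition maps are constant in flat trivializations. Projecting the connection gives a holomorphic connection on $L_0^{-1}\otimes M$. Its degree $k_0-2g+2$ is therefore zero.
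\end{proof}

\begin{prop}\label{p:unique}
Suppose that $m\geq g$ or that $k_0\leq1$. Then at most one component $\C$ of $\D_k$ satisfies $t_0\in p(\overline\C)$.
\end{prop}

\begin{proof}
Let $\C$ be such a component, and put $Y=\overline\C\cap p^{-1}(t_0)$. This is a non-empty compact analytic set. It is cut out by $3g-3$ equations in a space of pure dimension $k$, so $\dim Y\geq k-3g+3$.

We claim that $Y$ meets $Z$. Otherwise Lemma~\ref{l:avoid} gives
\[
k_0+2m-3g+3\leq m+k_0-2g+2,
\]
that is, $m\leq g-1$. By hypothesis we must then have $k_0\leq1$, and so $0\leq\delta\leq k_0+1-g\leq0$. The last assertion of the lemma now gives $k_0=2g-2\geq2$, a contradiction.

Since $Z$ is a connected set of smooth points, exactly one irreducible component of $\Q_k$ meets it. That component is $\overline\C$, and this determines $\C$.
\end{proof}

\section{Proof of Theorems~\ref{t:main} and~\ref{t:common}}\label{s:proof}

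\begin{proof}[Proof of Theorem~\ref{t:main}]
By Theorem~\ref{t:existence} there is a structure with holonomy $\rho$ and order $k_0$, where $k_0\leq1$ in case (1) and $k_0\leq 2g+2$ in case (2). The parity assumption gives $k=k_0+2m$ with $m\geq0$ an integer. In case (2) we have $2m\geq2g-1$, and hence $m\geq g$. Bubbling this structure $m$ times shows that $\D_k$ is not empty.

By Proposition~\ref{p:onto}, every component $\C$ of $\D_k$ satisfies $p(\overline\C)=T_g$. By Proposition~\ref{p:unique}, there is at most one such component. So $\D_k$ is connected, and so is its quotient $\M_{k,\rho}$.

For the last assertion, bubble the given structure until it has order $k$, and apply Lemma~\ref{l:chain}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:common}]
Bubbling preserves the holonomy, which gives one implication. Conversely, let $\sigma_1$ and $\sigma_2$ have the same holonomy, and choose developing maps that are equivariant under the same $\rho$. By \eqref{e:degree} their orders have the same parity. Bubble them to structures $\sigma_1'$ and $\sigma_2'$ of a common order $k>4g$. We have just seen that $\D_k$ is connected. Proposition~\ref{p:common} gives a structure $\tau$ with $\sigma_i\leq\sigma_i'\leq\tau$ for $i=1,2$.
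\end{proof}

\begin{rem}\label{r:simple}
Suppose that $\sigma_1$ and $\sigma_2$ have only simple branch points. Then $\sigma_1'$ and $\sigma_2'$ can be chosen in $\D_k^s$, and the chain of Lemma~\ref{l:chain} uses only moves with $r=2$. For these moves both arcs in Lemma~\ref{l:exchange} have unbranched endpoints. So $\sigma_1$ and $\sigma_2$ are also related by bubblings and debubblings along arcs that avoid the branch points entirely.
\end{rem}

\section{Appendix: deformation spaces of line subsheaves}

We prove Proposition~\ref{p:Q}.

\subsection{Local equations}

The space $\Q_k$ is the relative Quot space of invertible subsheaves of $E$ of degree $d=(e+2g-2-k)/2$. We recall its usual local description.

Let $J\to T_g$ be the relative Picard variety of degree $d$. It is a manifold of dimension $4g-3$, proper over $T_g$. Over a small open set $\Omega\subset J$, choose a Poincar\'e line bundle. By the theory of cohomology and base change, there is a holomorphic family of linear maps between finite-dimensional spaces
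\[
u_j:A^0\to A^1,\qquad j=(t,M)\in\Omega,
\]
whose kernel and cokernel are $H^0$ and $H^1$ of $M^{-1}\otimes E_t$, compatibly with base change. By Riemann--Roch,
\[
\dim A^0-\dim A^1=e-2d+2-2g=k-4g+4 .
\]
Over $\Omega$, the space $\Q_k$ is the subspace of $\Omega\times\mathbb P(A^0)$ defined by $u_j(\phi)=0$. In particular $\Q_k$ is proper over $J$, and hence over $T_g$.

The morphisms $\phi$ and their Wronskians vary holomorphically on $\Q_k$. So the condition $W(\phi)=0$ is analytic. The condition that $\phi$ has a zero is also analytic, by the proper mapping theorem. This proves (2).

\subsection{Smoothness}

Fix a point $(t,M,[\phi])$ with $W(\phi)\neq0$, and write $X=X_t$ and $j=(t,M)$. The derivative of the equations is $(w,\dot\phi)\mapsto(\partial_wu)(\phi)+u_j(\dot\phi)$. It is onto if and only if the map
\[
\operatorname{ob}:T_jJ\to H^1(X,M^{-1}\otimes E_t),\qquad w\mapsto[(\partial_wu)(\phi)],
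\]
is onto. The class $\operatorname{ob}(w)$ is the obstruction to extending $\phi$ to first order along $w$.

To compute it, cover $X$ by discs carrying flat trivializations of $M^{-1}\otimes E_t$. The transition maps are $f_{\alpha\beta}g_{\alpha\beta}$, with $f_{\alpha\beta}$ scalar and $g_{\alpha\beta}$ constant. Along $w$, the gluing of the discs is deformed by vector fields $\xi_{\alpha\beta}$, which represent the image $\xi\in H^1(X,T_X)$ of $w$. Each $f_{\alpha\beta}$ is multiplied by some $1+\varepsilon h_{\alpha\beta}$. The matrices $g_{\alpha\beta}$ do not change, because $\rho$ is fixed. Up to sign, $\operatorname{ob}(w)$ is therefore represented in the trivialization $\beta$ by
\begin{equation}\label{e:cocycle}
\xi_{\alpha\beta}\cdot\phi_\beta+h_{\alpha\beta}\,\phi_\beta ,
\end{equation}
where the vector field differentiates the two components of $\phi_\beta$.

Let $L$ be the line subbundle containing the image of $\phi$, and let $D$ be the corresponding equivariant map. Differentiating $\phi$ and reducing modulo $L$ defines a morphism of line bundles
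\[
\theta:T_X\xrightarrow{\ dD\ }L^{-1}\otimes(E_t/L)\longrightarrow M^{-1}\otimes(E_t/L).
\]
It is non-zero because $W(\phi)\neq0$. By \eqref{e:cocycle}, the following diagram commutes up to sign:
\[
\begin{array}{ccccccc}
H^1(\mathcal O_X)&\longrightarrow&T_jJ&\longrightarrow&H^1(T_X)&\longrightarrow&0\\[3pt]
\big\downarrow{\scriptstyle\,\phi}&&\big\downarrow{\scriptstyle\,\operatorname{ob}}&&\big\downarrow{\scriptstyle\,\theta}&&\\[3pt]
H^1(M^{-1}\otimes L)&\longrightarrow&H^1(M^{-1}\otimes E_t)&\longrightarrow&H^1(M^{-1}\otimes(E_t/L))&\longrightarrow&0 .
\end{array}
\]
Its rows are exact. A non-zero morphism of line bundles on a curve has torsion cokernel, so it is onto on $H^1$. The two outer vertical maps are thus onto, and so is $\operatorname{ob}$. Hence $\Q_k$ is smooth at our point, of dimension
\[
(4g-3)+(k-4g+4)-1=k .
\]
This proves (1).

\subsection{The derivative of the projection}

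The tangent space of $\Q_k$ projects onto $\ker\operatorname{ob}\subset T_jJ$. Since the left vertical map in the diagram is onto, $\ker\operatorname{ob}$ projects onto the kernel of the right vertical map. That kernel is therefore the image of $dp$.

At a point of $\D_k$ we have $M=L$, and $\theta$ is the inclusion $T_X\to T_X(B)$. By Serre duality, the transpose of $H^1(T_X)\to H^1(T_X(B))$ is the inclusion $H^0(K^2(-B))\to H^0(K^2)$. Its image is the annihilator of the image of $dp$. This proves (3). \qed

\begin{thebibliography}{99}

\bibitem{Ba} S. Baba, \emph{$2\pi$-grafting and complex projective structures with generic holonomy}, Geom. Funct. Anal. 27 (2017).

\bibitem{Bi} G. Billon, \emph{Moduli spaces of marked branched projective structures on surfaces}, arXiv:2206.01419.

\bibitem{BHH} I. Biswas, V. Heu and J. Hurtubise, \emph{Isomonodromic deformations and very stable vector bundles of rank two}, arXiv:1703.07203.

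\bibitem{CDF} G. Calsamiglia, B. Deroin and S. Francaviglia, \emph{Branched projective structures with Fuchsian holonomy}, Geom. Topol. 18 (2014), 379--446; arXiv:1203.6038.

\bibitem{DM} P. Deligne and D. Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES 36 (1969).

\bibitem{DFT} D. Dinh, T. Figiel and J. Teschner, \emph{Stratification of opers with apparent singularities and isomonodromic bubbling}, arXiv:2610.22326.

\bibitem{FR} S. Francaviglia and L. Ruffoni, \emph{Local deformations of branched projective structures: Schiffer variations and the Teichm\"uller map}, arXiv:1911.05290.

\bibitem{GKM} D. Gallo, M. Kapovich and A. Marden, \emph{The monodromy groups of Schwarzian equations on closed Riemann surfaces}, Ann. of Math. 151 (2000), 625--704.

\bibitem{Go} W. Goldman, \emph{Projective structures with Fuchsian holonomy}, J. Differential Geom. 25 (1987).

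\bibitem{He} V. Heu, \emph{Stability of rank 2 vector bundles along isomonodromic deformations}, Math. Ann. 344 (2009).

\bibitem{LF1} T. Le Fils, \emph{Pentagon representations and complex projective structures on closed surfaces}, Ann. Inst. Fourier 73 (2023).

\bibitem{LF2} T. Le Fils, \emph{Holonomy of complex projective structures on surfaces with prescribed branch data}, J. Topol. 16 (2023); arXiv:2103.11451.

\bibitem{Ma} R. Mandelbaum, \emph{Branched structures and affine and projective bundles on Riemann surfaces}, Trans. Amer. Math. Soc. 183 (1973).

\bibitem{Ru1} L. Ruffoni, \emph{Bubbling complex projective structures with quasi-Fuchsian holonomy}, arXiv:1701.03524.

\bibitem{Ru2} L. Ruffoni, \emph{Multi(de)grafting quasi-Fuchsian complex projective structures via bubbles}, Differential Geom. Appl. (2019); arXiv:1701.06090.

\bibitem{Ta} S. P. Tan, \emph{Branched $\mathbb{CP}^1$-structures on surfaces with prescribed real holonomy}, Math. Ann. 300 (1994).

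\bibitem{Tr} M. Troyanov, \emph{Prescribing curvature on compact surfaces with conical singularities}, Trans. Amer. Math. Soc. 324 (1991).

\end{thebibliography}

\end{document}
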